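\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Two-dimensional groups with vanishing second $\ell^2$-Betti number are homologically coherent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a 2-complex whose universal cover has vanishing second $\ell^2$-Betti number. We prove that $\pi_1X$ is locally indicable and that its finitely generated subgroups have type $\FP_2$. If $\pi_1X$ is hyperbolic, or $X$ is compact and non-positively curved, then these subgroups are finitely presented, confirming a conjecture of Gromov and Wise in those cases.
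\end{abstract}

\section{Introduction}

\begin{definition}
We call a group \emph{coherent} if its finitely generated subgroups all have finite presentations, and \emph{homologically coherent} if they all have type $\FP_2$ over $\Z$. It is \emph{locally indicable} if each of them either is trivial or maps onto $\Z$.
\end{definition}

A conjecture going back to Gromov and Wise predicts that, in dimension two, coherence follows from the vanishing of the second $\ell^2$-Betti number; see \cite{Wis20,JL25}. We prove the homological form of this prediction for all 2-complexes, and the prediction itself under either of two standard curvature assumptions.

\begin{theorem}\label{thm: main}
Let $X$ be a connected 2-complex with $b_2^{(2)}(\wt X)=0$, and let $G=\pi_1X$.
\begin{enumerate}[(i)]
\item $G$ is locally indicable.
\item $G$ is homologically coherent.
\item If $G$ is hyperbolic, or $X$ is compact and non-positively curved, then $G$ is coherent.
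\end{enumerate}
\end{theorem}

Here \emph{non-positively curved} means that $X$ is built from convex Euclidean or hyperbolic polygons and is locally CAT(0). Items (i) and (ii) need no finiteness hypothesis on $X$. They apply, for instance, to every group $G$ that has a presentation of deficiency one and satisfies $b_1^{(2)}(G)=0$, by the Euler characteristic formula. Item (i), together with \cite{JLA20}, also shows that the groups in Theorem \ref{thm: main} satisfy the strong Atiyah conjecture.

The conjecture in question is the following.

\begin{conjecture}\label{conj: GW}
If $X$ is a compact aspherical 2-complex with $b_2^{(2)}(\wt X)=0$, then $\pi_1X$ is coherent.
\end{conjecture}

On the way to proving that all one-relator groups are coherent, Jaikin-Zapirain and Linton showed that a \emph{locally indicable} group of cohomological dimension two with $b_2^{(2)}=0$ is homologically coherent \cite{JL25}. For hyperbolic groups this can be upgraded to coherence by a theorem of Gersten \cite{Ger96}. More recently, Fisher, Linton and S\'anchez-Peralta proved that a finitely generated, virtually RFRS group of cohomological dimension at most two is coherent if and only if its second $\ell^2$-Betti number vanishes \cite{FLS26}.

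Both results concern groups that are known in advance to be virtually locally indicable. The main new point here is item (i): for 2-complexes, that hypothesis holds automatically. We do not prove Conjecture \ref{conj: GW} in full. For general $X$, the step from $\FP_2$ to finite presentability remains open.

Item (i) also bears on the question of whether amenable groups of cohomological dimension two are solvable. Degrijse proved this when the integral group ring is a domain \cite{Deg16}. We remove that assumption in geometric dimension two.

\begin{corollary}\label{cor: amenable}
Every amenable group with a 2-dimensional classifying space is solvable.
\end{corollary}

Our plan is taken from Louder and Wilton's proof that one-relator groups with torsion are coherent \cite{LW20}. They fold maps to $X$ into immersions $Y\to X$, establish an Euler characteristic inequality for the folded complexes, and conclude that a subgroup with few generators has few relations. Their inequality comes from the $w$-cycles theorem. In looking for an $\ell^2$ substitute, one meets the difficulty that $Y\to X$ need not be $\pi_1$-injective, so the hypothesis gives no direct information about the universal cover of $Y$. We avoid this by keeping the coefficient module $\ell^2G$ fixed, and folding only by means of infinite cyclic covers. An argument of Adams then shows that $H_2(Y;\ell^2G)=0$, which yields the inequality, and hence item (i). With local indicability in hand, relations can be counted over a division ring as in \cite{JL25}. One more fold turns the count into a finite presentation when $X$ is non-positively curved. In the last section, the same count is applied to Poincar\'e duality groups of dimension three.

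\section{Towers}

From now on, complexes are simplicial of dimension at most two, and maps between them are simplicial. Nothing is lost, since every 2-dimensional CW complex is homotopy equivalent to such a complex, and a polygonal complex becomes simplicial after two barycentric subdivisions. An \emph{immersion} is a map that is injective on the closed star of each vertex.

\begin{definition}[Tower]
A map $Y\to X$ is a \emph{tower} if it is a finite composition of maps between connected complexes, each of which is either a covering map or the inclusion of a subcomplex. The tower is \emph{cyclic} if each of the covering maps is regular with infinite cyclic deck group.
\end{definition}

Every tower is an immersion. The following standard lemma takes the place of the folding lemma \cite[Lemma 4.1]{LW20}. The construction is due to Papakyriakopoulos, and was brought into the study of 2-complexes by Howie \cite{How81}.

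\begin{lemma}[Tower lifting]\label{lem: tower}
Let $B$ and $X$ be connected complexes, with $B$ finite. Any map $B\to X$ has factorizations $B\to Y\to X$ of both of the following kinds, with $Y$ finite and connected.
\begin{enumerate}[(i)]
\item $Y\to X$ is a cyclic tower, and $H^1(Y;\Q)\to H^1(B;\Q)$ is injective.
\item $Y\to X$ is a tower, and $\pi_1B\to\pi_1Y$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_0$ be the image of $B$ in $X$. Suppose that a surjective lift $B\to Y_k$ has been constructed, and that it lacks the required property. In case (i), some epimorphism $\pi_1Y_k\to\Z$ kills the image of $\pi_1B$, and we let $\wh Y_k\to Y_k$ be the associated infinite cyclic cover. In case (ii), let $\wh Y_k\to Y_k$ be the cover associated to the image of $\pi_1B$. In both cases $B$ lifts to $\wh Y_k$. Let $Y_{k+1}$ be the image of a lift.

The projection $Y_{k+1}\to Y_k$ is surjective. If it were injective, its inverse would be a section of a connected cover of degree greater than one, which is impossible. So $Y_{k+1}$ has more simplices than $Y_k$. No $Y_k$ has more simplices than $B$, and therefore the process stops.
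\end{proof}

\section{A bound on the Euler characteristic}

Let $X$ be a connected complex and $G=\pi_1X$. A right $\Z G$-module $V$ defines a local system on $X$, which can be pulled back along any map $Y\to X$. We write $C_*(Y;V)$ for the finitely supported chains with these coefficients. There are no 3-simplices, so $H_2(Y;V)$ is simply the group of 2-cycles.

The case of interest is $V=\ell^2G$. The 2-cycles supported on a finite subcomplex of $X$ then form a Hilbert $G$-module, and $b_2^{(2)}(\wt X)$ is the supremum of the von Neumann dimensions of these modules; see \cite[Chapters 1 and 6]{Luc02}. Only the zero Hilbert module has dimension zero, so
\[
b_2^{(2)}(\wt X)=0\quad\Longleftrightarrow\quad H_2(X;\ell^2G)=0\,.
\]
If this holds then $\pi_2X=H_2(X;\Z G)$ vanishes too, because $\Z G\subseteq\ell^2G$. In that case $X$ is aspherical, and $G$ is torsion-free of cohomological dimension at most two.

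The next lemma adapts an argument of Adams \cite{Ada55} (see also \cite{HS83}) to local coefficients.

\begin{lemma}\label{lem: Adams}
If $H_2(X;V)=0$ and $Y\to X$ is a cyclic tower, then $H_2(Y;V)=0$.
\end{lemma}
\begin{proof}
A 2-cycle in a subcomplex is a 2-cycle in the whole complex. By induction on the height of the tower, it therefore suffices to consider a complex $Z\to X$ with $H_2(Z;V)=0$ and an infinite cyclic cover $\wh Z\to Z$.

Let $t$ generate the deck group. The local system on $\wh Z$ is pulled back from $Z$, so $t$ acts on $C_*(\wh Z;V)$ by a chain map. Choosing one lift of each simplex identifies $C_j(\wh Z;V)$ with the group of Laurent polynomials in $t$ with coefficients in $C_j(Z;V)$. Under this identification, the projection to $Z$ is evaluation at $t=1$.

Suppose that $z\in C_2(\wh Z;V)$ is a non-zero cycle. A Laurent polynomial that vanishes at $1$ is divisible by $t-1$, and the division shortens its range of exponents. We may therefore write
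\[
z=(t-1)^kz'
\]
with $k\geq0$ and $z'(1)\neq 0$. Multiplication by $t-1$ is injective and commutes with the boundary map, so $z'$ is a cycle. Then $z'(1)$ is a non-zero element of $H_2(Z;V)$, a contradiction.
\end{proof}

We can now prove the inequality that stands in for the $w$-cycles theorem \cite[Theorem 3.1]{LW20}.

\begin{theorem}\label{thm: chi}
Suppose that $b_2^{(2)}(\wt X)=0$. Let $Y\to X$ be a cyclic tower with $Y$ finite. If the image of $\pi_1Y$ in $G$ is non-trivial, then $\chi(Y)\leq0$.
\end{theorem}
\begin{proof}
Let $n_j$ be the number of $j$-simplices of $Y$. The chain complex $C_*(Y;\ell^2G)$ has the form
\[
(\ell^2G)^{n_2}\stackrel{\partial_2}{\longrightarrow}(\ell^2G)^{n_1}\stackrel{\partial_1}{\longrightarrow}(\ell^2G)^{n_0}\,.
\]
The boundary maps are given by right multiplication by matrices over $\Z G$, so they are bounded operators that commute with the left action of $G$.

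Because $Y$ is connected, the kernel of the adjoint $\partial_1^*$ is isomorphic to the space of vectors in $\ell^2G$ fixed by the image of $\pi_1Y$. This image is infinite, since $G$ is torsion-free, and so it fixes no non-zero vector. Hence $\partial_1$ has dense image, and additivity of the von Neumann dimension gives
\[
\dim_G\ker\partial_1=n_1-n_0\,.
\]
By Lemma \ref{lem: Adams}, $\partial_2$ is injective. The closure of its image is thus a submodule of $\ker\partial_1$ of dimension $n_2$. It follows that $n_2\leq n_1-n_0$.
\end{proof}

Howie and Wise used towers to pass from inequalities of this kind to local indicability \cite{How82,Wis22}. Only cyclic towers are needed for this purpose.

\begin{corollary}\label{cor: indicable}
If $b_2^{(2)}(\wt X)=0$ then $G$ is locally indicable.
\end{corollary}
\begin{proof}
Suppose that $H\leq G$ is non-trivial, is generated by $r$ elements, and does not map onto $\Z$. Its abelianization is finite, so the generators satisfy $r$ relations $w_1,\ldots,w_r$ whose exponent-sum vectors are linearly independent. Let $B$ be the presentation complex of
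\[
\langle x_1,\ldots,x_r\mid w_1,\ldots,w_r\rangle\,.
\]
Then $H^1(B;\Q)=0$. After triangulating $B$ finely enough, the homomorphism $\pi_1B\to H\leq G$ is induced by a simplicial map $B\to X$.

Factor this map as $B\to Y\to X$ using Lemma \ref{lem: tower}(i). Then $H^1(Y;\Q)=0$, and so
\[
\chi(Y)=1+\dim H_2(Y;\Q)\geq1\,.
\]
But the image of $\pi_1Y$ in $G$ contains $H$, so this contradicts Theorem \ref{thm: chi}.
\end{proof}

\section{Counting relations}

Let $H=F/N$, where $F$ is free of finite rank $r$. The \emph{relation module} $P=N/[N,N]$ fits into an exact sequence
\[
0\to P\to(\Z H)^r\to\Z H\to\Z\to0\,,
\]
and $H$ has type $\FP_2$ exactly when $P$ is finitely generated. The following lemma, which is due to Jaikin-Zapirain and Linton \cite{JL25}, converts a bound on the number of independent relations into finite generation. We recall its proof.

\begin{lemma}\label{lem: count}
Let $H$ be a finitely generated group of cohomological dimension at most two, and let $D$ be a division ring containing $\Z H$. If $H_2(H;D)$ is finite-dimensional over $D$, then $H$ has type $\FP_2$.
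\end{lemma}
\begin{proof}
The kernel of $D\otimes_{\Z H}P\to D^r$ is $H_2(H;D)$, so
\[
\dim_D\bigl(D\otimes_{\Z H}P\bigr)\leq r+\dim_DH_2(H;D)<\infty\,.
\]
Choose finitely many elements of $P$ whose images span $D\otimes_{\Z H}P$.

The assumption on dimension implies that $P$ is projective, hence a direct summand of a free module $E$. The chosen elements lie in a submodule $E_0$ spanned by finitely many basis elements of $E$. Since $E$ embeds in $D\otimes_{\Z H}E$, we obtain
\[
P\subseteq E\cap(D\otimes_{\Z H}E_0)=E_0\,.
\]
The retraction $E\to P$ therefore maps $E_0$ onto $P$.
\end{proof}

The division ring is supplied by a theorem of Jaikin-Zapirain and L\'opez-\'Alvarez. Let $\mathcal{N}(H)$ be the von Neumann algebra of $H$, and let $\mathcal{U}(H)$ be the algebra of affiliated operators. The latter is the Ore localization of $\mathcal{N}(H)$ at its non-zero-divisors \cite[Theorem 8.22]{Luc02}.

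\begin{theorem}[\cite{JLA20}]\label{thm: division ring}
If $H$ is locally indicable, then the division closure $D_H$ of $\mathbb{C}H$ in $\mathcal{U}(H)$ is a division ring.
\end{theorem}

\begin{lemma}\label{lem: subgroups}
If $b_2^{(2)}(\wt X)=0$ then $H_2(H;D_H)=0$ for every subgroup $H\leq G=\pi_1X$.
\end{lemma}
\begin{proof}
Let $X_H$ be the cover of $X$ associated to $H$. It is a classifying space for $H$. We have $C_*(X_H;\ell^2H)=C_*(X;V)$, where
\[
V=\ell^2H\otimes_{\Z H}\Z G=\bigoplus_{Hg\in H\backslash G}\ell^2(Hg)
\]
is a submodule of $\ell^2G$. Hence $H_2(X_H;\ell^2H)=0$.

Now let $z$ be a 2-cycle of $X_H$ with coefficients in $D_H\subseteq\mathcal{U}(H)$. It has finitely many non-zero coefficients, so there is a non-zero-divisor $a\in\mathcal{N}(H)$ such that $az$ has coefficients in $\mathcal{N}(H)$. The right $\Z H$-module $\mathcal{N}(H)$ embeds in $\ell^2H$, and therefore $az=0$. Since $a$ is invertible in $\mathcal{U}(H)$, we conclude that $z=0$.
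\end{proof}

To pass from $\FP_2$ to finite presentability in non-positive curvature, we use a Morse-theoretic argument in the style of Bestvina and Brady \cite{BB97}. The facts about CAT(0) complexes that it relies on can be found in \cite[Chapters I.7, II.1 and II.5]{BH99}.

\begin{lemma}\label{lem: Morse}
Let $X$ be compact, connected and non-positively curved. If a connected complex $Z$ immerses in $\wt X$, then $\pi_1Z$ is free.
\end{lemma}
\begin{proof}
List the vertices of $\wt X$ as $v_0,v_1,\ldots$ in such a way that $d(v_0,v_k)$ is non-decreasing. Let $L_k$ be the subgraph of the link of $v_k$ spanned by the vertices that precede $v_k$.

We claim that $L_k$ is a forest. For $k\geq1$, let $\xi$ be the point of the link of $v_k$ determined by the geodesic to $v_0$. Any point $w\in L_k$ is an earlier vertex or lies on an edge joining two earlier vertices. Balls in $\wt X$ are convex, so $d(v_0,w)\leq d(v_0,v_k)$. By the CAT(0) law of cosines, the angle at $v_k$ between $v_0$ and $w$ is less than $\pi/2$. Thus, in the angular metric on the link, $L_k$ lies in the open ball of radius $\pi/2$ about $\xi$. The link has girth at least $2\pi$, so this ball contains no embedded cycle. This proves the claim.

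Let $Z_k\subseteq Z$ be the subcomplex spanned by the preimages of $v_0,\ldots,v_k$. No two preimages of $v_k$ are adjacent. So $Z_k$ is obtained from $Z_{k-1}$ by attaching, for each preimage $u$ of $v_k$, the cone on the link of $u$ in $Z_k$. That link embeds in $L_k$, and hence is a finite forest. The cone therefore deformation retracts to the union of its base, the vertex $u$, and one edge from $u$ to each component of the base.

Let $\Gamma_k$ be the graph consisting of the vertices of $Z_k$ and the edges selected in this way up to stage $k$. By induction, each inclusion $\Gamma_k\to Z_k$ is a homotopy equivalence. Passing to the union, $\pi_1Z$ is the fundamental group of the graph $\bigcup_k\Gamma_k$.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Item (i) is Corollary \ref{cor: indicable}.

Let $H=F/N$ be a finitely generated subgroup of $G$. It has cohomological dimension at most two, and it is locally indicable by (i). So $D_H$ is a division ring by Theorem \ref{thm: division ring}, and $H_2(H;D_H)=0$ by Lemma \ref{lem: subgroups}. Lemma \ref{lem: count} shows that $H$ has type $\FP_2$, which proves (ii).

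Gersten proved that, in a hyperbolic group of cohomological dimension at most two, every subgroup of type $\FP_2$ is hyperbolic, and in particular finitely presented \cite{Ger96}. This gives (iii) when $G$ is hyperbolic.

Suppose finally that $X$ is compact and non-positively curved. By (ii), finitely many elements of $N$ generate the relation module. Let $N_0$ be their normal closure in $F$. Then $N=N_0[N,N]$, so $N/N_0$ is perfect. Realize the homomorphism $F/N_0\to H\leq G$ by a map $B\to X$, where $B$ is a finite complex with $\pi_1B=F/N_0$. Lemma \ref{lem: tower}(ii) factors this map as
\[
B\to Y\to X\,,
\]
where $Y$ is finite, the first map is $\pi_1$-surjective and the second is an immersion.

The homomorphism $\pi_1Y\to G$ has image $H$. Its kernel $K$ is a quotient of $N/N_0$, and so is perfect. On the other hand, the cover of $Y$ associated to $K$ immerses in $\wt X$, so $K$ is free by Lemma \ref{lem: Morse}. Therefore $K$ is trivial, and $H\cong\pi_1Y$ is finitely presented.
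\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: amenable}]
Let $G$ be such a group. If its cohomological dimension is at most one, then it is free and amenable, hence cyclic. Otherwise $G$ is infinite, so $b_2^{(2)}(G)=0$ by the theorem of Cheeger and Gromov \cite{CG86}. By Theorem \ref{thm: main}(i), $G$ is locally indicable, and it follows that $\Z G$ is a domain \cite{Hig40}. An amenable group of cohomological dimension two whose integral group ring is a domain is solvable \cite{Deg16}.
\end{proof}

\section{Poincar\'e duality groups}

Lemma \ref{lem: count} only asks for $H_2(H;D)$ to be finite-dimensional, so any bound in terms of the rank of $H$ will do. Poincar\'e duality in dimension three provides such a bound. This gives a partial answer to the question of whether $\mathrm{PD}_3$ groups are homologically coherent; see \cite{Hil20} for background. The use of complementary components below is in the spirit of Kapovich and Kleiner \cite{KK05}.

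\begin{theorem}\label{thm: PD3}
Let $H$ be a finitely generated subgroup of a $\mathrm{PD}_3$ group $G$. If $\Z H$ embeds in a division ring $D$, then $H$ has type $\FP_2$.
\end{theorem}
\begin{proof}
Type $\FP_2$ is invariant under commensurability, so we may assume that $G$ is orientable and that $H$ is infinite and of infinite index. Then $H$ has cohomological dimension at most two \cite{Str77}. Suppose that $H$ is generated by $r$ elements. By Lemma \ref{lem: count}, it is enough to show that $\dim_DH_2(H;D)\leq r$.

Let $\wh M$ be the coinduced module, consisting of the functions $f:G\to D$ such that $f(xh)=f(x)h$ for all $h\in H$. The induced module $M\subseteq\wh M$ consists of those functions that are supported on finitely many cosets $xH$. Shapiro's lemma and Poincar\'e duality give $D$-linear isomorphisms
\[
H_2(H;D)\cong H_2(G;M)\cong H^1(G;M)\quad\text{and}\quad H^1(G;\wh M)\cong H^1(H;D)\,.
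\]
The last space has dimension at most $r$. By the long exact sequence in cohomology, it remains to prove that $H^0(G;\wh M/M)=0$.

Let $\Lambda$ be the Cayley graph of $G$, with edges from $x$ to $sx$ for $s$ in a finite generating set, so that $H$ acts on the right. Suppose that $f\in\wh M$ is $G$-invariant modulo $M$. Then there is a non-empty finite union $A$ of cosets $xH$ such that $f$ is constant on each component $C$ of the graph obtained from $\Lambda$ by deleting $A$. Only finitely many $H$-orbits of edges meet $A$, so these components fall into finitely many $H$-orbits.

If $Ch=C$ for some non-trivial $h\in H$, then the value $c$ of $f$ on $C$ satisfies $c(h-1)=0$, and so $c=0$. Otherwise, the edges joining $C$ to $A$ lie in distinct $H$-orbits, so there are finitely many of them. Since $G$ is one-ended and $A$ is infinite, $C$ is finite in this case. Thus $f$ is supported on $A$ together with finitely many orbits of finite sets, and $f\in M$.
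\end{proof}

By Theorem \ref{thm: division ring}, locally indicable $\mathrm{PD}_3$ groups are therefore homologically coherent. So are $\mathrm{PD}_3$ groups that are linear in characteristic zero. Indeed, such a group embeds in some $\mathrm{GL}_n(\Z_p)$ \cite{Cas76}, and so has a subgroup of finite index that lies in a uniform pro-$p$ group. The Iwasawa algebra of the latter is a Noetherian domain \cite[Chapter 7]{DDMS99}, and hence embeds in a division ring.

What is missing for general $\mathrm{PD}_3$ groups is an analogue of Corollary \ref{cor: indicable}. Its proof needs both the vanishing of $b_2^{(2)}$ and a 2-dimensional classifying space. The second requirement is a genuine restriction on groups of cohomological dimension two, in view of the recent counterexample to the Eilenberg--Ganea conjecture \cite{OAI26}. We expect that it can be removed.

\begin{conjecture}\label{conj: cd}
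A group of cohomological dimension two whose second $\ell^2$-Betti number vanishes is locally indicable.
\end{conjecture}

With the arguments above, Conjecture \ref{conj: cd} would extend Theorem \ref{thm: main}(ii) and Corollary \ref{cor: amenable} from geometric to cohomological dimension two.

\begin{thebibliography}{DDMS99}

\bibitem[Ada55]{Ada55} J.~F. Adams, \emph{A new proof of a theorem of W.~H. Cockcroft}, J. London Math. Soc. \textbf{30} (1955).

\bibitem[BB97]{BB97} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem[BH99]{BH99} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cas76]{Cas76} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[CG86]{CG86} J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986).

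\bibitem[DDMS99]{DDMS99} J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press, 1999.

\bibitem[Deg16]{Deg16} D.~Degrijse, \emph{Amenable groups of finite cohomological dimension and the zero divisor conjecture}, preprint, 2016.

\bibitem[FLS26]{FLS26} S.~P. Fisher, M.~Linton and P.~S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem[Ger96]{Ger96} S.~M. Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2}, J. London Math. Soc. (2) \textbf{54} (1996).

\bibitem[Hig40]{Hig40} G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc. (2) \textbf{46} (1940).

\bibitem[Hil20]{Hil20} J.~A. Hillman, \emph{Poincar\'e duality in dimension 3}, Open Book Series 3, Mathematical Sciences Publishers, 2020.

\bibitem[How81]{How81} J.~Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981).

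\bibitem[How82]{How82} J.~Howie, \emph{On locally indicable groups}, Math. Z. \textbf{180} (1982).

\bibitem[HS83]{HS83} J.~Howie and H.~R. Schneebeli, \emph{Homological and topological properties of locally indicable groups}, Manuscripta Math. \textbf{44} (1983).

\bibitem[JL25]{JL25} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025).

\bibitem[JLA20]{JLA20} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020).

\bibitem[KK05]{KK05} M.~Kapovich and B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005).

\bibitem[LW20]{LW20} L.~Louder and H.~Wilton, \emph{One-relator groups with torsion are coherent}, Math. Res. Lett. \textbf{27} (2020).

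\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[OAI26]{OAI26} OpenAI, \emph{A finitely generated counterexample to the Eilenberg--Ganea conjecture}, preprint, September 2026.

\bibitem[Str77]{Str77} R.~Strebel, \emph{A remark on subgroups of infinite index in Poincar\'e duality groups}, Comment. Math. Helv. \textbf{52} (1977).

\bibitem[Wis20]{Wis20} D.~T. Wise, \emph{An invitation to coherent groups}, in: What's next? The mathematical legacy of William P. Thurston, Ann. of Math. Stud. 205, Princeton University Press, 2020.

\bibitem[Wis22]{Wis22} D.~T. Wise, \emph{Coherence, local indicability and nonpositive immersions}, J. Inst. Math. Jussieu \textbf{21} (2022).

\end{thebibliography}

\end{document}
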